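\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\EDiam}{\mathrm{EDiam}}
\newcommand{\IDiam}{\mathrm{IDiam}}
\newcommand{\Null}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\gen}[1]{\langle #1 \rangle}
\newcommand{\one}{\mathsf{1}}
\newcommand{\two}{\mathsf{2}}
\newcommand{\Proof}{\noindent\emph{Proof. }}
\newcommand{\qed}{\hspace*{\fill}\rule{1ex}{1ex}\par\medskip}

\begin{document}

\title{\textbf{Linear extrinsic and arbitrary intrinsic diameter \\ for filling--discs and van Kampen diagrams}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Bridson and Riley showed that the intrinsic diameter function of a finitely presented group, or of the universal cover of a closed Riemannian manifold, can exceed the extrinsic one by a polynomial factor of any degree. They asked how large the gap can be. We prove that a bound on extrinsic diameter places no restriction on intrinsic diameter. Every finitely generated, recursively presented group embeds without distortion in a finitely presented group whose extrinsic diameter function is linear. We also determine which functions are intrinsic diameter functions and which are extrinsic ones, and we show that any two functions $e\preceq f$ of the first kind are the extrinsic and intrinsic diameter functions of a single group.
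\medskip

\noindent{\footnotesize\textbf{Mathematics Subject Classification: 20F65, 20F10, 53C23}\\
\emph{Key words and phrases:} isodiametric function, extrinsic diameter, word problem, Higman embedding}
\end{abstract}

\section{Introduction and preliminaries}\label{intro}

Let $M$ be a closed connected Riemannian manifold, and let $F:\mathbb{D}^2\to\widetilde M$ be a disc spanning a loop in its universal cover. The \emph{extrinsic} diameter of $F$ is the diameter of its image. Its \emph{intrinsic} diameter is the diameter of $\mathbb{D}^2$ when a path $p$ is assigned the length of $F\circ p$. Taking the infimum over discs, and then the supremum over loops of length at most $l$, yields functions $\EDiam_{\widetilde M}(l)\le\IDiam_{\widetilde M}(l)$.

Bridson and Riley \cite{BR} proved that for every $\alpha>0$ there are $M$ and $\beta>0$ with $\EDiam_{\widetilde M}\preceq l^{\beta}$ and $\IDiam_{\widetilde M}\succeq l^{\alpha+\beta}$. They asked for the best general upper bound on $\IDiam$ in terms of $\EDiam$, and for an example in which one function is polynomial and the other exponential. The first question is repeated in \cite[Open Question 3.3.2]{Riley}, and we know of no gap in the literature larger than theirs (cf.\ \cite{Hayes}). We will show that the two functions can simultaneously be as small and as large as possible.

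\begin{thm}\label{manifold}
There is a closed connected Riemannian manifold $M$ such that $\EDiam_{\widetilde M}(l)\preceq l$, while $\IDiam_{\widetilde M}\succeq\IDiam_{\widetilde N}$ for every closed connected Riemannian manifold $N$. No recursive function bounds $\IDiam_{\widetilde M}$ from above.
\end{thm}

[Here $f\preceq g$ means that $f(n)\le Cg(Cn+C)+Cn+C$ for some constant $C$ and all $n$, and $f\simeq g$ means $f\preceq g\preceq f$. We call $f$ \emph{linear} if $f\preceq n$.]

\medskip

We will work with groups. Let $\gen{X\mid R}$ be a finite presentation of $G$, and let $w$ be a \emph{null--homotopic} word, that is, one representing $1$. Consider the words $\prod_i u_ir_i^{\pm1}u_i^{-1}$, with $r_i\in R$, that are freely equal to $w$. Then $\IDiam(w)$ is the least possible value of $\max_i\ell(u_i)$, where $\ell$ denotes length. And $\EDiam(w)$ is the least radius of a ball about $1$ in the Cayley graph that contains the path traced by such a word. Maximising over $\ell(w)\le n$ gives $\IDiam_G(n)$ and $\EDiam_G(n)$.

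We use three facts from \cite{BR}. Up to an error $O(\ell(w))$, these quantities are the least intrinsic and extrinsic diameters of van~Kampen diagrams for $w$ (Section~2.1 there). Up to $\simeq$, the functions do not depend on the presentation (Theorem~9.1), and when $G=\pi_1M$ they agree with their Riemannian counterparts (Theorem~1.2). Since all finitely presented groups are fundamental groups of closed manifolds, our results on groups carry over to manifolds.

\begin{thm}\label{embedding}
Every finitely generated, recursively presented group $G$ is an undistorted subgroup of a finitely presented group $H$ for which $\EDiam_H$ is linear. If $G$ is finitely presented, one can also arrange that $\IDiam_H\simeq\IDiam_G$.
\end{thm}

We can say exactly which functions occur. Let $\Sigma$ be a finite set and $\Omega\subseteq\Sigma^*\times\N$. The \emph{domain} of $\Omega$ is its projection to $\Sigma^*$. For $w$ in the domain let $p_\Omega(w):=\min\{m\mid(w,m)\in\Omega\}$, and put
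$$f_\Omega(n)\ :=\ n+\max\{\,p_\Omega(w)\mid w\text{ is in the domain and }\ell(w)\le n\,\},$$
where $\max\emptyset=0$. Call $\Omega$ \emph{fast} if membership of $(w,m)$ can be decided in deterministic time $2^{O(\ell(w)+m)}$. Call a function \emph{admissible} if it is $\simeq f_\Omega$ for some fast $\Omega$, and \emph{enumerable} if it is $\simeq f_\Omega$ for some recursively enumerable $\Omega$.

\begin{thm}\label{spectrum}
Up to $\simeq$, the following hold for finitely presented groups.
\begin{enumerate}
\item[\textup{(1)}] The intrinsic diameter functions are precisely the admissible functions.
\item[\textup{(2)}] The extrinsic diameter functions are precisely the enumerable functions.
\item[\textup{(3)}] If $e\preceq f$ are admissible, there is a group $H$ with $\EDiam_H\simeq e$ and $\IDiam_H\simeq f$.
\end{enumerate}
\end{thm}

A non--decreasing function $f(n)\ge n$ is admissible if it can be computed in time $2^{O(f(n))}$: take $\Omega=\{(w,f(\ell(w)))\}$. So the pairs in (3) include $(n,2^n)$, and $(n^\alpha,n^\beta)$ for all rational $1\le\alpha\le\beta$.

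There is a more familiar description. For a deterministic Turing machine, let $T(w)$ be the running time on a halting input $w$, and let $T(n)\ge1$ be the maximum over halting inputs of length at most $n$. The admissible functions are those $\simeq n+\log T(n)$ for some machine. Indeed, the set of $(w,m)$ such that a given machine halts on $w$ within $2^m$ steps is fast. Conversely, given a fast $\Omega$, use the machine that tests $(w,0),(w,1),\dots$ in turn, idling for $2^m$ steps at the $m$th test.

\begin{thm}\label{complexity}
Let $f$ be admissible. A finitely generated group embeds in a finitely presented group $H$ with $\IDiam_H\preceq f$ if and only if its null--homotopic words are the halting inputs of a deterministic Turing machine with $\log T\preceq f$. In that case the embedding can be made undistorted, with $\IDiam_H\simeq f$ and $\EDiam_H$ linear.
\end{thm}

For example, a finitely generated group embeds in a finitely presented group of polynomial intrinsic diameter exactly when its word problem is in \textsc{exptime}.

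The ``only if'' half of Theorem~\ref{complexity} is a known application of folding; see Birget \cite{Birget}. The theorem is an analogue for diameter of the result of Birget, Ol'shanskii, Rips and Sapir \cite{BORS} on Dehn functions. The closest precedent for Theorem~\ref{spectrum}(1) is due to Sapir, Birget and Rips \cite[Theorem~1.3]{SBR}. They realise $T^3$ as an intrinsic diameter function whenever $T$ is the time function of a possibly non--deterministic machine and $T^4$ is superadditive; see \cite{DR} for a recent application. That Higman's embedding \cite{Higman} can be made undistorted is a theorem of Ol'shanskii \cite{Ol}.

One question about pairs remains. When $e$ is enumerable but not admissible, we do not determine exactly which intrinsic diameter functions can accompany it.

\subsection{A sketch of the proof of Theorem~\ref{embedding}}

A diagram can be intrinsically enormous and yet wrap around a few short loops in the Cayley graph. We arrange that every null--homotopic word has a diagram of essentially this kind.

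Suppose $G$ is finitely presented. For each word $v$ we adjoin a copy $G_v$ of $G$ whose generators have length $O(\ell(v))$. We impose relations saying that $G_v$ collapses if $v=1$ in $G$, and that $v=1$ in $G$ if $v=1$ in $G_v$. (The conditional collapse is inspired by the Adian--Rabin construction \cite{Rabin}.) These relations do no harm to $G$. Now suppose $v=1$. Take any diagram for $v$, however large, and copy it into $G_v$. Since $G_v$ has collapsed, all of its vertices land on the same point, and the whole copy lies within distance $O(\ell(v))$ of that point. The second relation converts it into a filling of $v$.

The difficulty is that we have added infinitely many generators and relations, and must replace them by finitely many while increasing lengths and diameters only linearly. Proposition~\ref{implications} does this. It also allows us to simulate $T$ steps of a computation within intrinsic diameter $O(\log T)$. A diagonal argument shows that this cannot be bettered, which leads to the exact values in Theorem~\ref{spectrum}.

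\subsection{The organisation of this article}

Section~\ref{calculus} sets up notation and states Proposition~\ref{implications}. Sections~\ref{collapse} and \ref{machines} use it to obtain upper bounds on extrinsic and intrinsic diameter, respectively. Section~\ref{lower} supplies lower bounds. The theorems above are deduced in Section~\ref{main}. The proof of Proposition~\ref{implications}, which uses nothing from Sections~\ref{collapse}--\ref{main}, occupies Sections~\ref{laws section} and \ref{implications section}.

\section{Linear consequences and tight extensions}\label{calculus}

\subsection{Keeping track of diameter}

An \emph{alphabet} is a countable set of letters, each with a positive integer weight. In a finite alphabet all weights are $1$. Words need not be reduced, and $\ell(w)$ is the total weight of $w$. Every group $G$ comes with a generating alphabet. We write $|g|$ for the least length of a word representing $g$, and $\Null(G)$ for the set of null--homotopic words. A subgroup is \emph{undistorted} if its own length function is at most a constant times the ambient one. We put $[x,y]=xyx^{-1}y^{-1}$. Implicit constants never depend on the words under consideration.

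For a set of words $R$, let $R\gen n$ be the \emph{subgroup} of the free group generated by the $uru^{-1}$ with $r\in R$ and $\ell(u),\ell(r)\le n$. We will often use the following two observations without comment.
\begin{itemize}
\item If $w$ is carried to $w'$ by moves $uvu'\to uv'u'$ in which $\ell(u)\le n$ and $vv'^{-1}\in R\gen m$, then $ww'^{-1}\in R\gen{m+n}$. The number of moves is immaterial.
\item If all words in $S$ of length at most $n$ lie in $R\gen m$, then $S\gen n\subseteq R\gen{m+n}$.
\end{itemize}
Write $R\vdash S$, and say that $S$ \emph{follows linearly} from $R$, if $s\in R\gen{O(\ell(s))}$ for all $s\in S$. This relation is transitive.

For a finite presentation with relators $R$, the least $n$ such that $w\in R\gen n$ differs from $\IDiam(w)$ by at most a constant. So intrinsic diameter is linear if and only if $R\vdash\Null(G)$. The null--homotopic elements of the free group with $\EDiam\le m$ form a subgroup $\mathcal E_m$, and
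\begin{equation}\label{E}
R\gen n\subseteq\mathcal E_{2n},\qquad u\,\mathcal E_m u^{-1}\subseteq\mathcal E_{m+\ell(u)}.
\end{equation}

\begin{defn}
A group $H$ is a \emph{tight extension} of $G$ by $S\subseteq\Null(H)$ if its alphabet is that of $G$ together with finitely many further letters, $G$ is an undistorted subgroup of $H$, and $S\cup\Null(G)\vdash\Null(H)$. It is a \emph{finite} tight extension if $S$ can be taken finite.
\end{defn}

Tight extensions can be composed, and $S$ can always be enlarged within $\Null(H)$. If $H$ is a finite tight extension of a finitely presented group $G$, then $H$ is finitely presented and $\IDiam_H\preceq\IDiam_G$.

Deleting null--homotopic syllables shows that $\Null(A)\cup\Null(B)\vdash\Null(A*B)$. The same holds for $A\times B$ once we add the commutators of generators of $A$ with generators of $B$. In particular, free and direct products of two groups of linear intrinsic diameter have linear intrinsic diameter.

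\subsection{Isometric HNN extensions}

\begin{lemma}\label{HNN}
Let $\|\cdot\|$ be a subadditive function on a group $V$ with $C^{-1}|v|\le\|v\|\le C|v|$. Let $\alpha_j:E_j\to V$ be finitely many monomorphisms, defined on subgroups of $V$, that preserve $\|\cdot\|$. For each $j$ let $Y_j$ be a set of words representing elements of $E_j$, and for $y\in Y_j$ let $\bar y$ be a word representing $\alpha_j(y)$. Assume that
\begin{itemize}
\item[$(*)$] every $e\in E_j$ is a product $y_1^{\pm1}\cdots y_m^{\pm1}$, with $y_i\in Y_j$, such that $\ell(y_i)$, $\ell(\bar y_i)$ and $|y_1^{\pm1}\cdots y_i^{\pm1}|$ are $O(|e|)$ for all $i$.
\end{itemize}
Then $H=\gen{V,\,t_j\mid t_j^{-1}et_j=\alpha_j(e)\ (e\in E_j)}$ is a tight extension of $V$ by the set $S$ of all $t_j^{-1}yt_j\bar y^{-1}$ with $y\in Y_j$.
\end{lemma}

\Proof We drop the index $j$. Take $e\in E$. Let $u_i$ and $\bar u_i$ be geodesic words for the $i$th partial product in $(*)$ and for its image under $\alpha$. All have length $O(|e|)$. Two words in $\Null(V)$ and one in $S$, each of length $O(|e|)$, serve to rewrite
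$$t^{-1}u_it\,\bar u_i^{-1}\ \to\ t^{-1}u_{i-1}\,y_i^{\pm1}t\,\bar y_i^{\mp1}\,\bar u_{i-1}^{-1}\ \to\ t^{-1}u_{i-1}t\,\bar u_{i-1}^{-1}.$$
So $t^{-1}u_mt\bar u_m^{-1}\in(S\cup\Null(V))\gen{O(|e|)}$.

Now suppose a word $v_0t^{\pm1}v_1\cdots t^{\pm1}v_k$ of length $n$ represents $v\in V$. Make each $v_i$ geodesic. If $k>0$, Britton's Lemma provides a subword $t^{-1}v_it$ with $v_i\in E$, or $tv_it^{-1}$ with $v_i\in\alpha(E)$. Replace it by a geodesic word for $\alpha^{\pm1}(v_i)$, and then replace the merged syllable by a geodesic. This does not increase $k+\sum_i\|v_i\|$. So the process passes only through words of length $O(n)$, and it ends with a geodesic word for $v$. Thus $|v|=O(n)$, and if $v=1$ the original word lies in $(S\cup\Null(V))\gen{O(n)}$. \qed

Condition $(*)$ is automatic when $Y_j$ is a finite generating set and $E_j$ is undistorted.

\subsection{Terms, schemes and implications}

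Fix finite alphabets $X$ and $Z$, and let $F(X)$ and $F(Z)$ be the free groups on them. For $\g=(g_1,\dots,g_k)\in F(Z)^k$ put $|\g|:=1+\sum|g_j|$. A \emph{term over $X$} is a map $F(Z)^k\to F(X)$ that is a pointwise product of finitely many constants and maps $\g\mapsto\iota(g_j)^{\pm1}$, where each $\iota:F(Z)\to F(X)$ is a homomorphism. Substituting terms over $Z$ for the variables of a term gives a term.

Next fix finitely many \emph{function symbols}. A symbol $y$ of arity $k$ contributes a letter $y(\g)$ of weight $|\g|$ for each $\g\in F(Z)^k$. Let $X^+$ consist of $X$ and all these letters. A \emph{scheme} is a pointwise product of finitely many terms over $X$ and maps $\g\mapsto y(\tau_1(\g),\dots,\tau_r(\g))^{\pm1}$, where the $\tau_i$ are terms over $Z$. Its value at $\g$ is a word over $X^+$ of length $O(|\g|)$.

Let $\mu$ and $\nu$ be schemes in the same variables, and let $B$ be a group with alphabet $X^+$. The \emph{implication} $\mu\Rightarrow\nu$ \emph{holds} in $B$ if $\nu(\g)=1$ in $B$ for every $\g$ such that $\mu(\g)=1$ in $B$. When $\mu$ is the empty word we speak of the \emph{identity} $\nu$.

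\begin{prop}\label{implications}
Suppose we are given finitely many implications that hold in $B$. Then there are a group $H$ with a finite alphabet $Y\supseteq X$, a finite set $S\subseteq\Null(H)$, and for each letter $y(\g)$ a word over $Y$, its \emph{name}, of length between $|\g|$ and $O(|\g|)$, with the following properties. Replacing letters by their names embeds $B$ as an undistorted subgroup of $H$ and, with this replacement understood,
\begin{enumerate}
\item[\textup{(1)}] $S\cup\Null(B)\vdash\Null(H)$;
\item[\textup{(2)}] $\nu(\g)\in\big(S\cup\{\mu(\g)\}\big)\gen{O(|\g|)}$ for each of the implications $\mu\Rightarrow\nu$ and all $\g$.
\end{enumerate}
\end{prop}

\section{How to make extrinsic diameter linear}\label{collapse}

\begin{thm}\label{linear}
Every finitely presented group $G$ has a finite tight extension $H$ for which $\EDiam_H$ is linear.
\end{thm}

\Proof Let $G=\gen{X\mid R}$. Let $B$ be the free product of $G$ and of one copy $G_v$ of $G$ for each $v\in F(X)$ that is non--trivial in $G$. Take $Z=X$ and one binary function symbol $y$. Let $y(v,u)$ represent the image of $u$ in $G_v$ if $v\ne1$ in $G$, and let it represent $1$ otherwise. The following hold in $B$:
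\begin{enumerate}
\item[(a)] the identity $y(v,u)\,y(v,u')\,y(v,uu')^{-1}$;
\item[(b)] the identity $y(v,r)$, for each $r\in R$;
\item[(c)] the implications $u\Rightarrow y(v,u)$ and $v\Rightarrow y(v,u)$;
\item[(d)] the implication $y(v,v)\Rightarrow v$.
\end{enumerate}
Let $H$ and $S$ be supplied by Proposition~\ref{implications}, and enlarge $S$ to include $R$. Killing the letters $y(v,u)$ retracts $B$ onto $G$, so $G$ is undistorted in $B$ and hence in $H$.

We claim that $S\cup\Null(G)\vdash\Null(B)$. Given a word of length $n$ in $\Null(B)$, first use (c) to delete every $y(v,u)^{\pm1}$ for which $v=1$ in $G$. What remains is a product of syllables from the free factors of $B$, and one of these is null--homotopic. If that syllable is over $X$, it is in $\Null(G)$. Otherwise use (a) to merge it into one letter $y(v,u)$. Then $|u|\le n$ and $u=1$ in $G$, so (c) removes that letter. Repeat until nothing is left. All words involved have length $O(n)$, which proves the claim. So $H$ is a tight extension of $G$ by $S$, and $S$ is a set of defining relators for $H$.

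By \eqref{E}, it now suffices to show that if $v\in F(X)$ is trivial in $G$ and $|v|\le n$, then $v\in\mathcal E_{O(n)}$ in $H$. We may assume that $n$ is at least the length of each $r\in R$. Let $J\le F(Y)$ be generated by the names of the $y(v,u)$ with $|u|\le n$. Choose $m=O(n)$ so that these names have length at most $m$, and so that $\mathcal E_m$ contains the instances of (a) and (b) involving only these letters.

The key point is that $J$ normalises $\mathcal E_m$. Let $z$ be one of the generators of $J$ or its inverse. Because $v=1$ in $G$, the word $z$ is null--homotopic in $H$, and so it traces a \emph{loop} in the ball of radius $m$ about $1$. If $\prod u_ir_i^{\pm1}u_i^{-1}$ traces a path in this ball, then so does $\prod zu_ir_i^{\pm1}u_i^{-1}z^{-1}$.

Consider the homomorphism $F(X)\to J\mathcal E_m/\mathcal E_m$ defined by $x\mapsto y(v,x)$ for $x\in X$. By (a) and induction on $|u|$, it sends $u$ to $y(v,u)$ whenever $|u|\le n$. By (b) it kills $R$, and therefore it kills $v$. So $y(v,v)\in\mathcal E_m$. Finally, (d) and \eqref{E} give $v\in\mathcal E_{m+O(n)}$. \qed

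\section{Turing machines and intrinsic diameter}\label{machines}

\begin{prop}\label{TM}
Let $G$ be a group with a finite alphabet $X$. Consider a deterministic Turing machine whose inputs are words over $X$ and which halts only on null--homotopic words. Then $G$ has a tight extension by a finite set $S$ such that $w\in S\gen{O(\ell(w)+\log T(w))}$ for every halting input $w$.
\end{prop}

We will perform the computation in a finite simple group, as in Barrington's theorem \cite{Barrington}. We need the theorem of Maurer and Rhodes \cite{MR}: if $Q$ is a finite non--abelian simple group, then every function $Q^k\to Q$ is given by a word in the variables with constants from $Q$.

\medskip

\Proof \emph{The automaton.} We may pass to a one--tape machine, since this changes the running time by at most a polynomial in $\ell(w)+T(w)$. Its computation is then that of a cellular automaton on cells $0,1,2,\dots$, as follows. There is a finite set $\Gamma$ of cell contents, which includes a blank and a copy $\Sigma$ of $X^{\pm1}$. On input $w\in\Sigma^*$ the initial row is $\kappa w$ followed by blanks, where $\kappa\in\Gamma^*$ is fixed. Cell $0$ never changes, and the next content of cell $i+1$ is a function $\delta$ of the contents of cells $i,i+1,i+2$. A distinguished symbol appears in cell $1$ when, and only when, the machine has halted.

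Enlarge $\Gamma$, extending $\delta$ arbitrarily, so as to identify it with a finite non--abelian simple group $Q$ in which the distinguished symbol is the identity. Let $W$ be a word with constants that gives $\delta$. Write $c(w,t,i)$ for the content of cell $i$ at time $t$ when the initial row is $w\in\Gamma^*$ followed by blanks. It is determined by the following rules, in which $\gamma\in\Gamma$ and $\varnothing$ is the empty word:
\begin{equation}\label{rules}
\begin{gathered}
c(\varnothing,0,i)=\text{blank},\qquad c(\gamma w,0,0)=\gamma,\qquad c(\gamma w,0,i+1)=c(w,0,i),\\
c(w,t+1,0)=c(w,t,0),\\
c(w,t+1,i+1)=W\big(c(w,t,i),\,c(w,t,i+1),\,c(w,t,i+2)\big).
\end{gathered}
\end{equation}

Let $\Delta=\{\one,\two\}$ and $Z=\Gamma\sqcup\Delta$. Identify $\Delta^*$ with $\N$ by $d_1\cdots d_k\mapsto\sum d_j2^{k-j}$. The pairs $(j,j+1)$ are then the $(\two^k,\one^{k+1})$ and the $(u\one\two^k,u\two\one^k)$ with $u\in\Delta^*$ and $k\ge0$. The triples $(i,i+1,i+2)$ are $(\varnothing,\one,\two)$, the $(j\one,j\two,j'\one)$ and the $(j\two,j'\one,j'\two)$, where $j'=j+1$. Moreover $\one^k$ and $\two^k$ are the images of any length $k$ word in $\Delta^*$ under two fixed endomorphisms of $F(Z)$. So, regarding $c$ as a function symbol, the rules \eqref{rules} are the values of finitely many schemes, with each variable confined to $\Gamma^*$ or to $\Delta^*$. In each case $|\g|$ is at most a constant times the length of the rule.

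\medskip

\noindent\emph{The group.} We use the finite alphabet $X\sqcup Q$, the symbol $c$, and unary symbols $p_A$ for $A=\Gamma,\Sigma,\Delta$. Let $B=G*Q*F$, where $F$ is free. For $(w,t,i)\in\Gamma^*\times\Delta^*\times\Delta^*$, the letter $c(w,t,i)$ represents the element of $Q$ defined above. For $g\in A^*$, the letter $p_A(g)$ represents $1$. All remaining letters $c(\cdot,\cdot,\cdot)$ and $p_A(\cdot)$ form a basis of $F$.

A product of letters $p_{A_j}(g_j)$ is trivial in $B$ only when every $g_j\in A_j^*$. So the following hold in $B$:
\begin{enumerate}
\item[(a)] the identities $p_A(\varnothing)$ and $p_A(a)$ for $a\in A$, and $p_A(g)\,p_A(g')\Rightarrow p_A(gg')$;
\item[(b)] $\prod_jp_{A_j}(g_j)\Rightarrow\nu(\g)$, for each scheme $\nu$ expressing \eqref{rules}, where $A_j^*$ is the set to which $g_j$ is confined;
\item[(c)] $p_\Sigma(w)\,p_\Delta(t)\,c(\kappa w,t,\one)\Rightarrow\bar w$, where $w\mapsto\bar w$ is the homomorphism $F(Z)\to F(X)$ that identifies $\Sigma$ with $X^{\pm1}$ and kills the other letters.
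\end{enumerate}
Take $H$ and $S$ from Proposition~\ref{implications}, and add the multiplication table of $Q$ to $S$.

\medskip

\noindent\emph{The estimates.} Suppose $g\in A^*$ has length $n\geq 2$, and cut it into halves $g'$ and $g''$. If $p_A(g')$ and $p_A(g'')$ lie in $S\gen m$, then (a) puts $p_A(g)$ in $S\gen{m+O(n)}$. Summing a geometric series gives $p_A(g)\in S\gen{O(n)}$. By (b), the rules \eqref{rules} follow linearly from $S$.

Next let $c=c(w,t,i)$ be a letter of weight $n$ with $(w,t,i)\in\Gamma^*\times\Delta^*\times\Delta^*$, and let $\hat c\in Q$ be its value. We claim that $c\hat c^{-1}\in S\gen{O(n)}$. The evaluation of $c$ by \eqref{rules} involves only letters $c'=c(w',t',i')$ in which $w'$ is a suffix of $w$ and $t'+i'\le t+i$. These have weight $O(n)$. Choose $m=O(n)$ so that $J:=S\gen m$ contains $q\rho q^{-1}$ whenever $q\in Q$ and $\rho$ is one of the rules involved or an entry of the multiplication table.

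The group $F(Y)$ acts on the right cosets of $J$, and the letters of $Q$ permute the cosets $Jq$ $(q\in Q)$ according to the multiplication in $Q$. Each rule expresses a letter $c'$ as a word in constants and earlier letters, and it is satisfied at each of the cosets $Jq$. By induction along the evaluation, $c'$ acts on these cosets in the same way as $\hat c'$. In particular $Jc=J\hat c$, as claimed.

So, using linear consequences of $S$, we can replace each such letter $c$ by its value and delete each trivial letter $p_A(g)$. This turns any word in $\Null(B)$ into a word in the generators of $G$, $Q$ and $F$, whence $S\cup\Null(G)\vdash\Null(B)$. Also $G$ is undistorted in $B$, being a retract. Thus $H$ is a tight extension of $G$ by $S$.

Finally, if the machine halts on $w$ at time $t$, then $c(\kappa w,t,\one)$ has value $1$. So the left side of (c) lies in $S\gen{O(\ell(w)+\log t)}$, and therefore so does the right side. \qed

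If the machine halts on \emph{all} of $\Null(G)$, then $H$ is finitely presented and $\IDiam_H\preceq n+\log T(n)$.

\section{Lower bounds}\label{lower}

\subsection{Restrictions on the two functions}

Membership in a finitely generated subgroup of a free group can be decided in polynomial time by Stallings folding \cite{Stallings}. So for a finite presentation $\gen{X\mid R}$, one can decide whether $w\in R\gen m$ in time polynomial in $\ell(w)$, the size of the presentation, and $(2|X|+1)^m$.

\begin{lemma}\label{necessary}
If $G$ is finitely presented, then $\IDiam_G$ is admissible and $\EDiam_G$ is enumerable.
\end{lemma}

\Proof The set $\{(w,m)\mid w\in R\gen m\}$ is fast. The set of $(w,m)$ with $w\in\Null(G)$ and $\EDiam(w)\le m$ is recursively enumerable: search for a product of conjugates of relators freely equal to $w$, together with proofs that each of its prefixes equals in $G$ a word of length at most $m$. \qed

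\subsection{The group $\Lambda$}

Both of our lower bounds use the following variant of a group of P.~Hall \cite{Hall}. Given a finite set $\Sigma$, let $Z=\Sigma\sqcup\{d\}$. Let $V$ be the group algebra of $F(Z)$ over $\mathbb F_2$, and let $*$ be the linear extension of $g\mapsto g^{-1}$. Make $V^3$ a group by
$$(\alpha,\beta,\zeta)(\alpha',\beta',\zeta')=(\alpha+\alpha',\ \beta+\beta',\ \zeta+\zeta'+\beta^*\alpha').$$
Let $F(Z)$ act by left multiplication on the first two coordinates, and put $\Lambda:=V^3\rtimes F(Z)$.

This group is generated by $Z$, $a:=(1,0,0)$ and $b:=(0,1,0)$. The elements $z_g:=[b,gag^{-1}]=(0,0,g)$, for $g\in F(Z)$, are independent central involutions. Words can be evaluated in $\Lambda$ in polynomial time. The third coordinate of the value of a word is a sum of elements $g^{-1}g'$, where $g$ and $g'$ are the images in $F(Z)$ of prefixes. Hence:
\begin{equation}\label{support}
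\text{if a word of length $n$ equals a product of distinct $z_g$, then each $|g|\le n$.}
\end{equation}

\subsection{A lower bound on intrinsic diameter that passes to overgroups}

\begin{prop}\label{diagonal}
For each admissible $f$ there is a finitely presented group $G_f$ with $\IDiam_{G_f}\preceq f$, such that $\IDiam_H\succeq f$ for every finitely presented group $H$ containing $G_f$.
\end{prop}

\Proof We may assume $f=f_\Omega$ with $\Omega\subseteq\Sigma^*\times\N$ fast. Write $p=p_\Omega$. List all pairs consisting of a finite presentation $\gen{X_j\mid R_j}$ and an assignment $\phi_j$ of words over $X_j$ to the generators of $\Lambda$, for $j=1,2,\dots$. Do this so that $|X_j|\le j$ and the $j$th pair can be written down in time polynomial in $j$. Regard $z_g$ as the word $[b,gag^{-1}]$, and define
$$D:=\big\{\,d^jw\ \big|\ j\ge1,\ w\text{ is in the domain of }\Omega,\ \phi_j(z_{d^jw})\notin R_j\gen{\lfloor p(w)/j\rfloor}\,\big\}.$$
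Since $(2j+1)^{p(w)/j}\le3^{p(w)}$, there is a machine that halts precisely on $D$ and takes time $2^{O(j+\ell(w)+p(w))}$ on input $d^jw\in D$, with a constant independent of $j$.

Let $G:=\Lambda/\gen{z_g\mid g\in D}$. A word of length $n$ is null--homotopic in $G$ if and only if it equals in $\Lambda$ a product of distinct $z_g$ with $g\in D$. By \eqref{support}, $\Null(G)$ is therefore the halting set of a machine with $\log T(n)=O(f(n))$. Proposition~\ref{TM} embeds $G$ in a finitely presented group $G_f$ with $\IDiam_{G_f}\preceq f$.

Suppose $H\supseteq G_f$ is finitely presented. For some $j$, the pair $\gen{X_j\mid R_j}$, $\phi_j$ describes $H$ and the embedding $G\to H$. Take $w$ in the domain of $\Omega$ and put $g=d^jw$. If $g\notin D$, then $\phi_j(z_g)$ is null--homotopic in $H$ by the definition of $D$. But then $z_g=1$ in $G$, which forces $g\in D$. So $g\in D$ after all. Thus $\phi_j(z_g)$ is a null--homotopic word of length $O(\ell(w)+1)$ that is not in $R_j\gen{\lfloor p(w)/j\rfloor}$. As $j$ is fixed, $\IDiam_H\succeq f$. \qed

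\subsection{Prescribing extrinsic diameter}

\begin{prop}\label{prescribe}
If $\Omega$ is recursively enumerable, there is a finitely presented group $H$ with $\EDiam_H\simeq f_\Omega$. If $\Omega$ is fast, one can also arrange that $\IDiam_H\simeq f_\Omega$.
\end{prop}

\Proof Take the direct product of $\Lambda$ with the $\mathbb F_2$--vector space that has a basis letter $y(w)$ for each $w\in F(Z)$. Let $B$ be its quotient by the central elements $y(w)z_{d^mw}$ for $(w,m)\in\Omega$. For a finite set $J$ write $y_J=\prod_{w\in J}y(w)$. An element of length $n$ in $B$ can be written as a word $uy_J$ of length at most $n$, with $u$ a word in the generators of $\Lambda$. By \eqref{support} we have the following criterion.

\begin{quote}
The word $uy_J$ is null--homotopic in $B$ if and only if there is a finite $I\subseteq\Omega$ such that $u=\prod_{(w,m)\in I}z_{d^mw}$ in $\Lambda$ and $J$ is the set of $w$ that occur an odd number of times in $I$. In that case $\ell(w)+m\le\ell(u)$ for all $(w,m)\in I$.
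\end{quote}

So $\Null(B)$ is recursively enumerable, and it is decidable in time $2^{O(n)}$ if $\Omega$ is fast. Apply Proposition~\ref{implications} to $B$, with no implications. The statements about $\Null(B)$ remain true when letters are replaced by names, as there are only $2^{O(n)}$ words of length at most $n$ to try. Next apply Proposition~\ref{TM} with a machine that halts on these words, and then apply Theorem~\ref{linear}. The result is a finitely presented group $K$, containing $B$ undistorted, such that $\EDiam_K$ is linear. If $\Omega$ is fast, $\IDiam_K$ is linear too.

Let $C$ be the image of $\Lambda$ in $K$. Obtain $H$ from $K$ by adjoining a letter $t$ and the finite set $R$ of relators $[t,x]$, for $x$ a generator of $\Lambda$.

\medskip

\noindent\emph{The upper bounds.} Apply Lemma~\ref{HNN} with $Y$ the set of all words representing elements of $C$. It shows that $\Null(H)$ follows linearly from $\Null(K)$ and the words $[t,v]$ with $v\in Y$. If such a $v$ has length $n$, then it equals a word $uy_J$ of length $O(n)$, and by the criterion $J$ lies in the domain of $\Omega$. For $w\in J$ and $m=p_\Omega(w)$, the element $y(w)$ equals $z_{d^mw}$, which is a word of length $O(1+\ell(w)+m)$ in the generators of $\Lambda$. So $[t,y(w)]\in(R\cup\Null(K))\gen{O(1+\ell(w)+m)}$.

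Moving $t$ across $uy_J$ one factor at a time, we conclude that every word of length $n$ in $\Null(H)$ lies in $(R\cup\Null(K))\gen{O(f_\Omega(O(n)))}$. Hence $\EDiam_H\preceq f_\Omega$, and $\IDiam_H\preceq f_\Omega$ if $\Omega$ is fast.

\medskip

\noindent\emph{The lower bounds.} Take $w$ in the domain of $\Omega$. The word $[t,y(w)]$ is null--homotopic and has length $O(1+\ell(w))$. Consider a van~Kampen diagram for it of extrinsic diameter $r$. A $t$--corridor joins the two $t$--edges of the boundary. One side of it maps to a path $1=v_0,v_1,\dots,v_k=y(w)$ whose edges are labelled by generators of $\Lambda$. The $v_i$ lie in $B$, which is undistorted in $H$, so $v_i=u_iy_{J_i}$ with $\ell(u_i)=O(r)$. We can take $u_0$ and $u_k$ empty, $J_0=\emptyset$ and $J_k=\{w\}$.

For some $i$, the symmetric difference $J$ of $J_i$ and $J_{i+1}$ contains $w$. If $x$ labels the edge from $v_i$ to $v_{i+1}$, then $u_{i+1}^{-1}u_ix\,y_J$ is null--homotopic in $B$. The criterion gives $(w,m)\in\Omega$ with $m\le\ell(u_i)+\ell(u_{i+1})+1$. So $p_\Omega(w)=O(r+1)$, and $f_\Omega\preceq\EDiam_H\preceq\IDiam_H$. \qed

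\section{Proofs of the main theorems}\label{main}

Suppose $G$ is finitely presented and $f\succeq\IDiam_G$ is admissible. Let $H(G,f)$ be the result of applying Theorem~\ref{linear} to $G*G_f$. It contains $G$ undistorted and has linear extrinsic diameter. Its intrinsic diameter is $\preceq f$ by tightness and $\succeq f$ by Proposition~\ref{diagonal}.

\medskip

\noindent\emph{Proof of Theorem~\ref{embedding}.} If $G$ is finitely presented, use $H(G,\IDiam_G)$, which is defined by Lemma~\ref{necessary}. In general $\Null(G)$ is the halting set of some machine, so Proposition~\ref{TM} first embeds $G$ without distortion in a finitely presented group. \qed

\noindent\emph{Proof of Theorem~\ref{spectrum}.} Parts (1) and (2) are Lemma~\ref{necessary} and Proposition~\ref{prescribe}. For (3), let $H_1=H(1,f)$, and use Proposition~\ref{prescribe} to obtain $H_2$ with $\EDiam_{H_2}\simeq\IDiam_{H_2}\simeq e$. Put $H=H_1*H_2$. The upper bounds on its diameter functions hold because $\Null(H_1)\cup\Null(H_2)\vdash\Null(H)$. The lower bounds hold because the retractions onto the factors increase neither diameter. \qed

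\noindent\emph{Proof of Theorem~\ref{complexity}.} If a finitely generated group embeds in $H=\gen{X\mid R}$, translate a given word into a word $w$ over $X$ and test whether $w\in R\gen m$ for $m=0,1,\dots$. This machine has $\log T\preceq\IDiam_H$. Conversely, given a machine with $\log T\preceq f$, Proposition~\ref{TM} provides an undistorted embedding in a finitely presented $G$ with $\IDiam_G\preceq f$. Pass to $H(G,f)$. \qed

\noindent\emph{Proof of Theorem~\ref{manifold}.} By Higman \cite{Higman}, there is a finitely presented group containing every finitely presented group. Embed it in a group $H$ as in Theorem~\ref{linear}, and take $M$ with $\pi_1M\cong H$. Since $H$ contains every $G_f$, we have $\IDiam_H\succeq f$ for all admissible $f$. By Lemma~\ref{necessary} this covers $\IDiam_{\pi_1N}$ for all $N$. A recursive bound on $\IDiam_H$ would solve the word problem in $H$, and so in every finitely presented group, contrary to the Novikov--Boone Theorem. \qed

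\begin{rem}
\textup{In this group $H$, a loop of length $n$ bounds an integral $2$--chain in a subcomplex of the Cayley $2$--complex with $2^{O(n)}$ cells. A soluble system of linear Diophantine equations has a solution of polynomial bit--size \cite[Chapter~5]{Schrijver}. So the homological Dehn function of $H$ is at most $2^{2^{O(n)}}$, although $H$ is finitely presented and its Dehn function has no recursive bound. Among groups of type $FP_2$, examples with unsolvable word problem and quartic homological Dehn function are given in \cite{BKS}.}
\end{rem}

\section{Laws and the rope trick}\label{laws section}

A \emph{law} of a group $G$ with finite alphabet $X$ is a term over $X$ all of whose values are null--homotopic. In this section we prove the following.

\begin{prop}\label{laws}
If $\tau$ is a law of $G$, then $G$ has a tight extension by a finite set $S$ such that $\tau(\g)\in S\gen{O(|\g|)}$ for all $\g$.
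\end{prop}

Let $\LL$ be the class of finitely generated groups that are undistorted subgroups of finitely presented groups of linear intrinsic diameter. It is closed under passing to finitely generated undistorted subgroups.

\subsection{The rope trick with linear control}

The next lemma is a metric version of Higman's rope trick \cite{Higman}, \cite[Section~IV.7]{LS}.

\begin{lemma}\label{rope}
Let $L\in\LL$ and $G$ have finite alphabets $Y$ and $X$, and suppose a homomorphism $\phi:F(Y)\to F(X)$ induces a homomorphism $L\to G$. Then $G$ has a tight extension by a finite set $S$ such that $\phi(v)\in S\gen{O(\ell(v))}$ for all $v\in\Null(L)$.
\end{lemma}

\Proof Let $L$ be undistorted in a finitely presented group $K$ of linear intrinsic diameter. We may assume that the alphabet of $K$ contains $Y$ and is disjoint from $X$. There is $\lambda\ge1$ with $|\phi(l)|\le\lambda|l|_K$ for all $l\in L$. So the monomorphism $(l,1)\mapsto(l,\phi(l))$ preserves the function $\|(k,g)\|:=\max\{\lambda|k|,|g|\}$ on $K\times G$.

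By Lemma~\ref{HNN}, the corresponding HNN extension is a tight extension of $K\times G$. It is therefore a tight extension of $G$ by the set $S$ consisting of the relators of $K$, the commutators of generators of $K$ with generators of $G$, and the relations $s^{-1}ys=y\phi(y)$ for $y\in Y$.

If $v\in\Null(L)$ has length $n$, then $S$ rewrites $s^{-1}vs$ as $v\phi(v)$ through words of length $O(n)$. Also $v\in S\gen{O(n)}$, because $\IDiam_K$ is linear. So $\phi(v)\in S\gen{O(n)}$. \qed

\begin{lemma}\label{sharp}
Let $K$ be finitely presented with linear intrinsic diameter, and let $C\le K$ be finitely generated and undistorted. Then
$$K^\sharp:=\gen{K,a,b\mid[cac^{-1},b]=1\ (c\in C)}\ \in\ \LL.$$
\end{lemma}

\Proof Let $K$ have relators $R$, and assume its alphabet contains a generating set $Z$ for $C$. Put $R':=\{[gag^{-1},b]\mid g\in F(Z)\}$.

The group $K^\sharp$ is the HNN extension of $K*\gen a$ in which $b$ centralises $E:=\gen{cac^{-1}\mid c\in C}$. Write $e\in E$ as a reduced product $\prod_{i=1}^mc_ia^{\pm1}c_i^{-1}$. By the normal form theorem for free products,
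$$|e|=m+|c_1|+\sum_{i<m}|c_i^{-1}c_{i+1}|+|c_m|.$$
So every $c_i$ and every partial product has length at most $|e|$. As $C$ is undistorted, $(*)$ holds for the words $gag^{-1}$ with $g\in F(Z)$. Lemma~\ref{HNN} gives $R\cup R'\vdash\Null(K^\sharp)$.

Let $P:=\gen{Z,a,b\mid R'}$. Then $P=(A\times A')\rtimes F(Z)$, where $A$ and $A'$ are free on the $F(Z)$--conjugates of $a$ and $b$. So $z\mapsto(z,z)$, $a\mapsto(a,1)$, $b\mapsto(1,b)$ embeds $P$ in $F(Z,a)\times F(Z,b)$. Its image consists of the $(u,v)$ such that $u$ and $v$ have the same image $g$ in $F(Z)$. Such a pair is represented in $P$ by the word $ug^{-1}v$. So $P$ is undistorted, and $P\in\LL$.

Apply Lemma~\ref{rope} to the natural map $P\to K^\sharp$. It gives a tight extension $H$ of $K^\sharp$ by a finite set $S$ with $S\vdash R'$. Then $R\cup S\vdash\Null(H)$, as required. \qed

\subsection{Proof of Proposition~\ref{laws}}

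On replacing $Z$ by a disjoint union of copies of itself, one for each variable, we may assume that $\tau$ has a single variable. So
$$\tau(g)=x_0\,\iota_1(g)^{\varepsilon_1}x_1\cdots\iota_k(g)^{\varepsilon_k}x_k,$$
with $x_i\in F(X)$ and $\varepsilon_i=\pm1$. Take $X$ and $Z$ to be disjoint, and let $\iota_0$ be the identity of $F(Z)$.

The group $K_1$ below is a simple $S$--machine in the sense of \cite{SBR}; such machines were used to impose laws in \cite{OS}. Its free subgroup $\Phi$ may be distorted, and steps (ii) and (iii) are there to circumvent this.

\medskip

\noindent(i) \emph{A group that generates the values of $\tau$.}

\smallskip

Let $\Phi$ be free on $W:=X\sqcup Z\sqcup\{p,q_0,\dots,q_k\}$, and let $\Theta=\{\theta_g\mid g\in F(Z)\}$ be a copy of $F(Z)$. Let $K_1:=\Phi\rtimes\Theta$, where $\theta_g$ fixes $X$, $Z$ and $p$, and $\theta_gq_i\theta_g^{-1}=q_i\iota_i(g)$.

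Equivalently, $K_1$ is the HNN extension of $V:=F(X,Z,p)\times\Theta$ with stable letters $q_i$ and relations $q_i^{-1}\theta_gq_i=\iota_i(g)\theta_g$. For large $\lambda$, the maps $\theta_g\mapsto\iota_i(g)\theta_g$ preserve $\|(f,\theta)\|:=\max\{|f|,\lambda|\theta|\}$. By Lemma~\ref{HNN}, $K_1$ has linear intrinsic diameter and $V$ is undistorted in it.

Define
$$h:=(q_0pq_0^{-1})\,x_0q_1^{\varepsilon_1}x_1\cdots q_k^{\varepsilon_k}x_k,\qquad h_g:=\theta_gh\theta_g^{-1}\in\Phi.$$
Then $h_g$ has length $O(1+|g|)$ in $\Phi$. The retraction $\pi:\Phi\to F(X)$ that kills $W\smallsetminus X$ sends $h_g$ to $\tau(g)$. Put $D:=\gen{h_g\mid g\in F(Z)}$ and $C_1:=\gen{\Theta,h}$. Then $C_1=D\rtimes\Theta$, so $C_1\cap\Phi=D$.

We claim that $C_1$ is undistorted in $K_1$. Consider the endomorphism of $K_1$ that kills $X$ and $q_1,\dots,q_k$ and fixes the other generators, followed by $x\mapsto q_0^{-1}xq_0$. It sends $\theta_g$ to $g\theta_g$ and $h$ to $p$, and so it maps $C_1$ into $V$. Now project to $F(X,Z,p)$. The generators $\theta_z$ $(z\in Z)$ and $h$ of $C_1$ go to distinct basis elements. So a reduced word of length $m$ in these generators has an image of length $m$ in $F(X,Z,p)$. As $V$ is undistorted, its length in $K_1$ is at least a fixed positive multiple of $m$.

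\medskip

\noindent(ii) \emph{The group $L:=\gen{W,a,b\mid[dad^{-1},b]\ (d\in D)}$ is in $\LL$.}

\smallskip

Let $K:=\Phi\times K_1$ and $C:=\Phi\times C_1$. By Lemma~\ref{sharp}, $K^\sharp\in\LL$. We have $K^\sharp=A\rtimes K$, where $A$ is the right--angled Artin group on the generators $a_\kappa=\kappa a\kappa^{-1}$ and $b_\kappa=\kappa b\kappa^{-1}$ $(\kappa\in K)$, in which $a_\kappa$ commutes with $b_{\kappa'}$ when $\kappa'^{-1}\kappa\in C$.

Let $\Phi'=\{(f,f)\mid f\in\Phi\}\le K$, and let $A'\le A$ be generated by the $a_\kappa$ and $b_\kappa$ with $\kappa\in\Phi'$. Killing the other generators retracts $A$ onto $A'$, so $A'$ is the right--angled Artin group on the induced subgraph. As $(f,f)\in C$ if and only if $f\in D$, the subgroup $A'\rtimes\Phi'$ is isomorphic to $L$.

To see that it is undistorted, take a word $\kappa_0y_1\kappa_1\cdots y_m\kappa_m$ representing one of its elements, with $y_i\in\{a,b\}^{\pm1}$ and the $\kappa_i$ words in the generators of $K$. Delete each $y_i$ for which $\kappa_0\cdots\kappa_{i-1}\notin\Phi'$. This amounts to applying the retraction $A\to A'$, so the element is unchanged. Every syllable from $K$ now represents an element of $\Phi'$. Replacing each by its projection to the first factor $\Phi$ gives a word over $W\cup\{a,b\}$ for the same element of $L$, and it is no longer than the original.

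\medskip

\noindent(iii) \emph{A homomorphism from a subgroup of index four.}

\smallskip

Let $F'\le F(W,a,b)$ consist of the elements in which $a$ and $b$ both have even exponent sum. Its image $L'$ in $L$ has index four, so $L'\in\LL$. Take a basis of $F'$ as the alphabet of $L'$.

Given a word representing an element of $F'$, keep those letters from $W^{\pm1}$ that are preceded by an even number of letters $a^{\pm1}$ and an even number of letters $b^{\pm1}$, discard all other letters, and apply $\pi$. This respects free reduction and defines a homomorphism $\phi:F'\to F(X)$.

In the relator
$$[dad^{-1},b]=d\,a\,d^{-1}\,b\,d\,a^{-1}\,d^{-1}\,b^{-1},$$
the four occurrences of $d^{\pm1}$ are preceded by the four different pairs of parities. So $\phi$ sends this relator to $\pi(d)$, and it sends each of its conjugates in $F(W,a,b)$ to a conjugate of $\pi(d)^{\pm1}$. Since $\tau$ is a law, $\pi(D)$ is trivial in $G$. Thus $\phi$ induces a homomorphism $L'\to G$.

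Finally, $[h_gah_g^{-1},b]$ is trivial in $L'$, has length $O(1+|g|)$ in $F'$, and is sent by $\phi$ to $\tau(g)$. Lemma~\ref{rope} completes the proof. \qed

\section{From implications to laws}\label{implications section}

We now prove Proposition~\ref{implications}. A single HNN extension will both provide the names and turn the implications into laws.

Let $B':=B*\gen o$, where $o$ is a new letter of infinite order. For each function symbol $y$, add $o\Rightarrow y(\g)$ to the list of implications; it holds vacuously in $B'$. Number the implications $\mu_j\Rightarrow\nu_j$. Let $F$ be free on a fresh copy of $Z$ and letters $c_j,c_j'$, and put $V:=B'*F$.

For an index $i=(j,\g)$ write $\mu_i=\mu_j(\g)$ and $\nu_i=\nu_j(\g)$. Define $U_i:=c_jg_1c_j\cdots g_kc_j\in F$, and define $U_i'$ likewise using $c_j'$. These elements are all distinct and non--trivial, they have length at least $|\g|$, and the product $U_i^{-1}U_i'$ is reduced as written. Put
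$$e_i:=U_i\mu_iU_i^{-1}\;U_i'\mu_iU_i'^{-1},\qquad\bar e_i:=U_i\mu_iU_i^{-1}\;\nu_i\;U_i'\mu_iU_i'^{-1}.$$
These words have length $O(|\g|)$. Call $i$ \emph{live} if $\mu_i\ne1$ in $B'$. If $i$ is not live, then $\nu_i=1$, because the implication holds, and so $e_i=\bar e_i=1$ in $V$.

For $v\in V$ let $|v|_F$ be the total length of the $F$--syllables in its normal form. This is also the least number of letters from $F$ in a word representing $v$, so it is subadditive and at most $|v|$.

Let $e$ be a reduced product of elements $e_i^{\pm1}$ with live indices, and let $\bar e$ be the corresponding product of the $\bar e_i^{\pm1}$. At each junction between factors we see $U^{-1}U''$, where $U$ and $U''$ are distinct members of the set of all $U_i$ and $U_i'$. So no junction syllable is trivial, and the normal forms of $e$ and $\bar e$ can be read off directly. They differ only in that a syllable $(U_i^{-1}U_i')^{\pm1}$ is split by $\nu_i^{\pm1}$ when $\nu_i\neq1$.

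It follows that the live $e_i$ freely generate a subgroup $E$, that $e_i\mapsto\bar e_i$ defines a monomorphism $\alpha:E\to V$, and that $|\bar e|_F=|e|_F$. Each factor contributes at least $2|\g|$ to $|e|_F$ through its middle syllable. So there is a constant $\lambda\ge1$ such that the lengths of the factors of $e$ sum to at most $\lambda|e|_F$, and likewise for $\bar e$. This establishes $(*)$, and it shows that $\alpha$ preserves $\|v\|:=\max\{|v|,\lambda|v|_F\}$.

By Lemma~\ref{HNN}, the HNN extension $H_1$ determined by $\alpha$, with stable letter $s$, is a tight extension of $V$, and hence of $B$, by the words
$$\rho_i:=s^{-1}e_is\,\bar e_i^{-1}.$$
Here we may include all indices $i$, since $\rho_i$ is also null--homotopic when $i$ is not live.

Let $Y_1$ consist of $X$, $o$, $s$ and the basis of $F$. For the index $i$ belonging to $o\Rightarrow y(\g)$, the relation $\rho_i=1$ says that
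$$y(\g)=(U_ioU_i^{-1})^{-1}\;s^{-1}e_is\;(U_i'oU_i'^{-1})^{-1}.$$
Take the word on the right as the name of $y(\g)$. It is a word over $Y_1$ whose length is between $|\g|$ and $O(|\g|)$, and as a function of $\g$ it is a term. Substituting names fixes words over $Y_1$ and changes lengths by a bounded factor. So if we now give $H_1$ the finite alphabet $Y_1$, then $B$ is still undistorted, and $\Null(H_1)$ still follows linearly from $\Null(B)$ and the $\rho_i$.

After the substitution, each of the finitely many maps $\g\mapsto\rho_{(j,\g)}$ is a law of $H_1$, and the word $\rho_{(j,\g)}$ has length at least $|\g|$. Apply Proposition~\ref{laws} to these laws in turn. We obtain a tight extension $H$ of $H_1$ by a finite set $S$ with $\rho_i\in S\gen{O(|\g|)}$ for all $i$. Then $B$ is undistorted in $H$, and (1) holds. Deleting the four occurrences of $\mu_i^{\pm1}$ from $\rho_i$ leaves a word freely equal to $\nu_i^{-1}$, which proves (2). \qed

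\begin{thebibliography}{99}

\bibitem{Barrington} D.~A.~Barrington, Bounded--width polynomial--size branching programs recognize exactly those languages in $NC^1$, \emph{J. Comput. System Sci.} 38 (1989), 150--164.

\bibitem{Birget} J.-C.~Birget, Functions on groups and computational complexity, arXiv:math/0202124.

\bibitem{BORS} J.-C.~Birget, A.~Yu.~Ol'shanskii, E.~Rips and M.~V.~Sapir, Isoperimetric functions of groups and computational complexity of the word problem, \emph{Ann. of Math.} 156 (2002), 467--518.

\bibitem{BKS} N.~Brady, R.~Kropholler and I.~Soroko, Homological Dehn functions of groups of type $FP_2$, preprint, 2021.

\bibitem{BR} M.~R.~Bridson and T.~R.~Riley, Extrinsic versus intrinsic diameter for Riemannian filling--discs and van Kampen diagrams, \emph{J. Differential Geom.} 82 (2009), 115--154; arXiv:math/0511004.

\bibitem{DR} P.~Dani and T.~Riley, The distortion of finitely generated subgroups in hyperbolic groups, arXiv:2611.26326.

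\bibitem{Hall} P.~Hall, Finiteness conditions for soluble groups, \emph{Proc. London Math. Soc.} (3) 4 (1954), 419--436.

\bibitem{Hayes} A.~Hayes, Intrinsic tame filling functions are equivalent to intrinsic diameter functions, arXiv:2103.11507.

\bibitem{Higman} G.~Higman, Subgroups of finitely presented groups, \emph{Proc. Roy. Soc. London Ser. A} 262 (1961), 455--475.

\bibitem{LS} R.~C.~Lyndon and P.~E.~Schupp, \emph{Combinatorial Group Theory}, Springer, 1977.

\bibitem{MR} W.~D.~Maurer and J.~L.~Rhodes, A property of finite simple non--abelian groups, \emph{Proc. Amer. Math. Soc.} 16 (1965), 552--554.

\bibitem{Ol} A.~Yu.~Ol'shanskii, On subgroup distortion in finitely presented groups, \emph{Sb. Math.} 188 (1997), 1617--1664.

\bibitem{OS} A.~Yu.~Ol'shanskii and M.~V.~Sapir, Embeddings of relatively free groups into finitely presented groups, arXiv:math/0005112.

\bibitem{Rabin} M.~O.~Rabin, Recursive unsolvability of group theoretic problems, \emph{Ann. of Math.} 67 (1958), 172--194.

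\bibitem{Riley} T.~R.~Riley, Filling functions, arXiv:math/0603059.

\bibitem{SBR} M.~V.~Sapir, J.-C.~Birget and E.~Rips, Isoperimetric and isodiametric functions of groups, \emph{Ann. of Math.} 156 (2002), 345--466.

\bibitem{Schrijver} A.~Schrijver, \emph{Theory of Linear and Integer Programming}, Wiley, 1986.

\bibitem{Stallings} J.~R.~Stallings, Topology of finite graphs, \emph{Invent. Math.} 71 (1983), 551--565.

\end{thebibliography}

\end{document}
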